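\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\A{{\mathcal A}}
\newcommand\DD{{\mathcal D}}
\newcommand\CC{{\mathcal C}}
\newcommand\BB{{\mathcal B}}
\newcommand\WW{{\mathcal W}}
\newcommand\NN{{\mathcal N}}
\newcommand\one{{\mathbf 1}}
\newcommand\bX{{\overline X}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The Faber--Krahn problem on $\Z^d$]{A $(\log N)^2$ law for the Faber--Krahn problem on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the subsets of $\Z^d$, $d\ge2$, that minimize the first Dirichlet eigenvalue of the lattice Laplacian among sets with $N$ points. We prove that, for large $N$, every such set deviates from the closest Euclidean ball by a distance of order exactly $(\log N)^2$. As a consequence, two optimal sets differ after translation by $O(N^{1-1/d}(\log N)^2)$ points, which improves the known bound $O(N^{1-1/(2d)})$, and large discrete balls are never optimal. The upper bound comes from a piecewise--affine extension of the eigenfunction, which is shown to solve the Euclidean free boundary problem at every scale up to a logarithmic error. The lower bound comes from the steps of the boundary near the coordinate axes.
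\end{abstract}

\maketitle

\section{Introduction}

The first Dirichlet eigenvalue of a finite set $X\subset\Z^d$ is the rate at which a random walk escapes from it. The Faber--Krahn problem on the lattice asks which sets with $N$ points make this rate smallest. Seen from afar the lattice resembles $\R^d$, where balls are the only minimizers, so an optimal set should be close to a ball of volume $N$. On the other hand, the lattice is not invariant under rotations, and some trace of its geometry should survive. This leads to the following question: how far from a ball is an optimal set?

Shlapentokh-Rothman \cite{SR} proved that, in the plane, rescaled optimal sets converge in measure to a disc. Cicalese, Kreutz, Leonardi and Morselli \cite{CKLM} made the convergence quantitative in every dimension. Combining an extension procedure with the sharp quantitative Faber--Krahn inequality of \cite{BDV}, they bounded the symmetric difference between suitably translated optimal sets by
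\begin{equation}\label{eq:known}
CN^{1-\frac1{2d}}.
\end{equation}
If $R$ is the radius of the ball, this amounts to a mean displacement of the boundary of order $\sqrt R$. Comparing energies in this way cannot give more, because the discretization error in the eigenvalue has relative size $1/R$ and the stability inequality is quadratic. For the edge--isoperimetric problem, the sharp size of the fluctuations is known to be $N^{(d-1+2^{1-d})/d}$ \cite{MS}. For the eigenvalue, to our knowledge, neither an improvement of \eqref{eq:known} nor a diverging lower bound on the deviation from a ball was available.

Here we determine the order of the largest displacement of the boundary, for all optimal sets and all dimensions. It is unbounded, but it grows only like $(\log N)^2$.

Our starting point is the method used by Dovetta \cite{D} for nonlinear Schr\"odinger ground states on metric grids with vanishing edgelength. A function is extended affinely on a triangulation that reproduces the Dirichlet energy of its vertex values exactly, and minimality then identifies the limit. The same triangulation appears in \cite{CKLM}. We use it to transfer to $\R^d$ both the energy and the conservation law associated with translations. The latter is linear in the displacement of the boundary, and this avoids the loss of a square root.

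\section{Setting and main results}

Let $d\geq2$. For $v:\Z^d\to\R$ and an edge $b=(x,x+e_i)$, write $D_bv=D_iv(x):=v(x+e_i)-v(x)$, and set
\[
\DD(v):=\sum_b(D_bv)^2,\qquad \Delta v(x):=\sum_{|y-x|=1}(v(y)-v(x)).
\]
For a finite set $X\subset\Z^d$, let $\partial X$ be the set of sites outside $X$ with a neighbour in $X$, and
\[
\lambda(X):=\min\Big\{\DD(v):\ v=0\text{ outside }X,\ \sum v^2=1\Big\}.
\]
We call $X$ \emph{optimal} if it minimizes $\lambda$ among sets of the same cardinality $N$. Adding an adjacent site to a connected set strictly lowers $\lambda$. Hence optimal sets exist and are connected. We always define $R$ by $|B_R|=N$.

\begin{theorem}\label{thm:up}
There are $C,N_0>0$, depending only on $d$, such that for every optimal set $X$ with $N\ge N_0$ points there is $z\in\R^d$ with
\[
\Z^d\cap B_{R-C(\log N)^2}(z)\subset X\subset B_{R+C(\log N)^2}(z).
\]
\end{theorem}

This estimate is sharp for every large optimal set.

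\begin{theorem}\label{thm:low}
There are $c,N_0>0$, depending only on $d$, such that, if $X$ is an optimal set with $N\ge N_0$ points and $\Z^d\cap B_{\rho_1}(y)\subset X\subset B_{\rho_2}(y)$ for some $y\in\R^d$ and $\rho_1\le\rho_2$, then
\[
\rho_2-\rho_1\ge c(\log N)^2 .
\]
\end{theorem}

The next statement follows at once.

\begin{corollary}\label{cor}
Let $N$ be large. Any two optimal sets $X,Y$ with $N$ points satisfy
\[
\min_{a\in\Z^d}|X\triangle(Y+a)|\le CN^{1-\frac1d}(\log N)^2,
\]
and no optimal set is the intersection of $\Z^d$ with a Euclidean ball.
\end{corollary}

We do not know whether the logarithm is needed in Corollary \ref{cor}, since the deviation in Theorem \ref{thm:low} is found on a small portion of the boundary. The threshold $N_0$ is obtained by compactness and is not explicit.

To compare $\Z^d$ with $\R^d$ we use, as in \cite{D}, the Kuhn simplexes
\[
a+\{x\in[0,1]^d: x_{\sigma(1)}\le\dots\le x_{\sigma(d)}\},\qquad a\in\Z^d,\quad\sigma\text{ a permutation},
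\]
and we denote by $\A v$ the continuous extension of $v:\Z^d\to\R$ that is affine on each of them.

Let us describe informally where the two logarithms come from. In $\R^d$, the free boundary condition is derived from infinitesimal deformations. On $\Z^d$ the smallest deformation moves a piece of the boundary by one unit. For a piece of size $r$, the resulting step costs an energy of order $r^{d-2}\log r$, as in line tension models for dislocations \cite{GM}. Hence each of the $\log R$ dyadic scales can displace the boundary by at most $C\log R$. Near a coordinate axis, the boundary is already a staircase with widely spaced steps. There, erasing a step releases a logarithmic energy, and a positive fraction of the scales do displace the boundary by $c\log R$, all in the same direction.

Several classical tools enter the proofs: polarization \cite{BS}, Lipschitz and density estimates in the spirit of \cite{AC}, and regularity at large scales by compactness as in \cite{AL}. Large--scale regularity was applied to eigenvalue optimizers in continuous periodic media in \cite{F}.

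Section \ref{sec:gen} gathers general estimates and Section \ref{sec:apriori} gives the first properties of optimal sets. Section \ref{sec:fb} derives the approximate free boundary condition. Theorems \ref{thm:up} and \ref{thm:low} are proved in Sections \ref{sec:up} and \ref{sec:low}.

\medskip
\noindent{\em Notation:} $c,C$ are positive constants depending only on $d$, and $N$ is always large. We write $x=(x',x_d)$, $v^+:=v(\cdot+e_d)$ and $\Box_s(x):=\{y\in\Z^d:|y-x|_\infty\le s\}$. The Laplacian of $\R^d$ is $\Delta_c$, and $\mu_d$ is the first Dirichlet eigenvalue of $B_1$. We denote by $\phi_1$ the smooth radial solution of $\Delta_c\phi_1+\mu_d\phi_1=0$ on all of $\R^d$ that is positive in $B_1$ and has $|\nabla\phi_1|=1$ on $\partial B_1$.

\section{General extension and lattice estimates}\label{sec:gen}

We begin with the extension operator. The energy identity below is the one used in \cite{D}.

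\begin{lemma}\label{lem:ext}
On each simplex $\partial_i\A v=D_bv$, where $b$ is the only lattice edge of the simplex parallel to $e_i$. The simplexes containing a given edge have total volume one. If $v$ has finite support $X$, then
\[
\int|\nabla\A v|^2=\DD(v),\qquad 0\le\sum v^2-\int(\A v)^2\le d\,\DD(v),\qquad |\{\A v\ne0\}|\le|X|+C|\partial X|.
\]
\end{lemma}
\begin{proof}
The vertices of a simplex form a path with one step in each direction, and each edge lies in exactly one translate of each of the $d!$ simplexes of the unit cube. This gives the first two claims and the identity. Next, $\sum v^2=\int\A(v^2)$, and $\A(v^2)-(\A v)^2$ is a variance of the vertex values, so it lies between $0$ and $d|\nabla\A v|^2$. Finally, a unit cube meeting $X$ either has all its vertices in $X$ or has one in $\partial X$.
\end{proof}

We shall use the standard interior estimate, which follows from the Green function and difference estimates in \cite[Chapters 4 and 6]{LL}: if $s\ge10$ and $|\Delta v|\le a$ on $\Box_s(x)$, then
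\begin{equation}\label{eq:int}
|v|+s|D_iv|\le C\Big(s^{-d}\sum_{\Box_s(x)}v^2\Big)^{1/2}+Cs^2a\qquad\text{on }\Box_{s/2}(x).
\end{equation}

\begin{lemma}\label{lem:sub}
Let $v\ge0$ have finite support and $-\Delta v\le CR^{-2}(v+a)$ on $\Z^d$, with $a\ge0$. Then $v\le C'(a+R^{-d}\sum v)$.
\end{lemma}
\begin{proof}
The function $e^{Ct/R^2}e^{t\Delta}(v+a)$ is nondecreasing in $t$, and the kernel of $e^{t\Delta}$ is $O(t^{-d/2})$. Take $t=R^2$.
\end{proof}

Call $Y\subset\Z^m$ \emph{monotone} if it is stable under moving any coordinate one step towards $0$.

\begin{lemma}\label{lem:count}
If $Y$ is monotone and $1\le s\le r$, a cube of side $r$ contains at most $Csr^{m-1}$ sites within distance $s$ of both $Y$ and its complement.
\end{lemma}
\begin{proof}
Discard the $O(sr^{m-1})$ sites within distance $s$ of a coordinate hyperplane. In each orthant, by monotonicity, a line parallel to the diagonal of the orthant contains at most $Cs$ of the remaining sites.
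\end{proof}

The last lemma is the conservation law for vertical translations. Given $\lambda\in\R$, let $L:=\Delta+\lambda$. For a function $v$, define $J_i[v](x)$, regarded as a current on the edge $(x,x+e_i)$, by
\begin{align*}
J_i[v](x)&:=\tfrac12\big(D_dv(x)+D_dv(x+e_i)\big)\,D_i(v+v^+)(x),\qquad i<d,\\
J_d[v](x)&:=D_dv(x)\,D_dv^+(x)-\tfrac12\sum_{i<d}\sum_\pm\big(v^+(x\pm e_i)-v^+(x)\big)^2+\lambda v^+(x)^2 .
\end{align*}
Its divergence is $\dv J(x):=\sum_i(J_i(x)-J_i(x-e_i))$.

\begin{lemma}\label{lem:cons}
For every $v$ one has $\dv J[v]=D_dv\cdot L(v+v^+)$.
\end{lemma}
\begin{proof}
Let $\Delta_i$ be the second difference in direction $e_i$, and put $\Gamma_i(v):=\frac12\sum_\pm(v(\cdot\pm e_i)-v)^2$. For $i<d$, the $i$-th term of the divergence is $D_dv\,\Delta_i(v+v^+)+\Gamma_i(v^+)-\Gamma_i(v)$. The last term is $D_dv\,(\Delta_d+\lambda)(v+v^+)-\sum_{i<d}(\Gamma_i(v^+)-\Gamma_i(v))$.
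\end{proof}

\section{A priori estimates on optimal sets}\label{sec:apriori}

From now on $X$ is optimal, $\lambda=\lambda(X)$, and $u$ is the first eigenfunction. It is positive on $X$, zero elsewhere, and normalized by $\sum u^2=R^{d+2}\int_{B_1}\phi_1^2$. Set
\[
U:=\A u,\qquad\Omega:=\{U>0\},\qquad\delta(x):=1+\dist(x,\partial X),\qquad Q(v):=\DD(v)-\lambda\sum v^2.
\]
Then $Q(u)=0$, $Lu=\one_{\partial X}\Delta u$, and optimality means that
\begin{equation}\label{eq:opt}
Q(v)\ge0\qquad\text{whenever $v$ is supported on at most $N$ sites.}
\end{equation}
Sampling the eigenfunction of $B_{R-\sqrt d}$ gives $\lambda\le(\mu_d+o(1))R^{-2}$. Lemma \ref{lem:ext} and the Faber--Krahn inequality in $\R^d$ give $\lambda\ge cR^{-2}$.

\begin{lemma}\label{lem:mono}
After a lattice translation, $u$ does not decrease when a coordinate moves one step towards $0$. In particular, $X$ is monotone.
\end{lemma}
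\begin{proof}
Let $\sigma$ be the reflection in $\{x_i=a\}$, with $a\in\frac12+\Z$, and let $H=\{x_i>a\}$. Let $v$ equal $\max(u,u\circ\sigma)$ on $H$ and $\min(u,u\circ\sigma)$ elsewhere, and put $\zeta=u-u\circ\sigma$. The function $v$ is a rearrangement of $u$ and $\DD(v)\le\DD(u)$, with strict inequality if $\zeta$ takes opposite signs at the ends of an edge in $H$. By \eqref{eq:opt} there is no such edge, and $Lv=0$ on the support of $v$.

The set $X'=(X\cup\sigma X)\cap H$ is connected, being obtained by folding $X$. If $\zeta(x)=0$ at some $x\in X'$, then $v(x)=v(\sigma x)>0$, and
\[
0=Lv(x)-Lv(\sigma x)=\sum_{y\in H,\ |y-x|=1}|\zeta(y)| .
\]
Hence $\zeta$ is positive, negative or zero throughout $X'$, and it vanishes on $H\setminus X'$. Its sign is that of $\sum_Hu-\sum_{H^c}u$. It remains to place the origin at a median of $u$ in each coordinate.
\end{proof}

\begin{lemma}\label{lem:lip}
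One has $c\le\Delta u\le C$ on $\partial X$, and
\[
|\partial X|\le CR^{d-1},\qquad u\le CR,\qquad|D_iu|\le C,\qquad|D_iD_ju|\le C/\delta .
\]
\end{lemma}
\begin{proof}
Let $m=u(x)$ be the minimum of $u$ on $X$ and let $y\in\partial X$. Applying \eqref{eq:opt} to $u-m\one_{\{x\}}+m\one_{\{y\}}$ gives $0\le 8dm^2-2m\Delta u(y)$. Thus $m\le\Delta u\le4dm$ on $\partial X$. Since $\sum_{\partial X}\Delta u=\lambda\sum u\le CR^{d-1}$ and $|\partial X|\ge cR^{d-1}$, we get $m\le C$.

For the opposite bound, let $w=D_du$. Multiplying Lemma \ref{lem:cons} by $x_d$ and using $Q(u)=0$,
\[
-\sum x_d\,w\,L(u+u^+)=\sum J_d[u]=\tfrac12\sum(w+w^+)^2\ge\tfrac12\sum w^2,
\]
where the inequality follows from Lemma \ref{lem:mono}. On a vertical line containing $n$ sites of $X$, at most two terms on the left are nonzero, and each is at most $Cnm^2$. Summing over the directions, $cR^d\le\DD(u)\le Cm^2N$. Hence $m\ge c$, and $|\partial X|\le CR^{d-1}$ follows.

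Lemma \ref{lem:sub} gives $u\le CR$. Where $|w|>4dm$, both ends of the edge are in $X$, so that $Lw=0$. Thus the same lemma applies to $(|w|-4dm)_+$, and $\sum|w|\le CR^d$ gives $|w|\le C$. The last bound is \eqref{eq:int} applied to $D_ju$, since $\delta\le CR$ on $X$.
\end{proof}

\begin{lemma}\label{lem:dens}
If $x\in X$ and $1\le r\le R$, then $|X\cap\Box_r(x)|\ge cr^d$.
\end{lemma}
\begin{proof}
Put $a(s)=|X\cap\Box_s(x)|$ and suppose that $a(r)\le\tau r^d$ with $\tau$ small. Then $r$ is large and $u\le Cr$ on $\Box_r(x)$. Let $r/2\le s<s'\le r$ with $s'-s\ge10$. The relative isoperimetric inequality in a cube, and summation of $Lu$ against a smooth cutoff, yield
\[
a(s)^{\frac{d-1}d}\le C|\partial X\cap\Box_s(x)|\le C(s'-s)^{-2}\,r\,a(s').
\]
So $a_n:=r^{-d}a(r/2+2^{-n-1}r)$ satisfies $a_{n+1}\le(C4^na_n)^{d/(d-1)}$ as long as $2^n\le cr$. For small $\tau$, induction gives $a_n\le\tau4^{-dn}$. At the last step we find $a(r/2)<1$, although $x\in X$.
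\end{proof}

We can now identify the limit, by the variational argument of \cite{D}.

\begin{proposition}\label{prop:conv}
As $N\to\infty$, $\lambda R^2\to\mu_d$ and $U(R\,\cdot)/R\to\phi_1\one_{B_1}$ uniformly and in $H^1(\R^d)$. Moreover $B_{R-o(R)}\subset\Omega\subset B_{R+o(R)}$.
\end{proposition}
\begin{proof}
Connectedness and Lemma \ref{lem:dens} give $X\subset B_{CR}$, so the rescaled functions are uniformly Lipschitz with uniformly bounded supports. By Lemmas \ref{lem:ext} and \ref{lem:lip}, $|\Omega|\le N+CR^{d-1}$. Any uniform limit therefore has the $L^2$ norm of $\phi_1\one_{B_1}$, Rayleigh quotient at most $\liminf\lambda R^2\le\mu_d$, and positivity set of measure at most $|B_1|$. By the equality case of the Faber--Krahn inequality it is a translate of $\phi_1\one_{B_1}$, and Lemma \ref{lem:mono} fixes the centre. The energies converge, which gives convergence in $H^1$. Finally, $\Omega\supset B_{R-o(R)}$ by uniform convergence. Hence $|\Omega\setminus B_R|=o(R^d)$, and Lemma \ref{lem:dens} gives the outer inclusion.
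\end{proof}

\section{An approximate free boundary condition}\label{sec:fb}

The constructions of this section depend on a direction $e\in\{\pm e_1,\dots,\pm e_d\}$. We write them for $e=e_d$. The other cases are obtained by permuting the coordinates and by $x\mapsto-x$, which preserve the triangulation. Let
\[
w:=D_du,\qquad\bX:=\{x:\ x_d<0,\ x+e_d\in X\},\qquad O:=\bX\setminus X .
\]
Each vertical line meeting $X$ contains exactly one site $(x',f(x'))$ of $O$, and $\bX=\{f(x')\le x_d<0\}$. In $\{x_d<0\}$ the function $w$ is nonnegative, vanishes outside $\bX$, and satisfies
\begin{equation}\label{eq:q}
w\,Lu^+=0,\qquad w\,Lu=q\one_O,\qquad\text{where }q:=u^+\Delta u\in[0,C]\text{ on }O.
\end{equation}
The quantity $q$ plays the role of $|\nabla u|^2$ on the boundary. By Lemma \ref{lem:cons}, for every constant $\Lambda$,
\begin{equation}\label{eq:div}
\dv\big(J[u]-\Lambda\one_{\bX}e_d\big)=(q-\Lambda)\one_O\qquad\text{in }\{x_d<0\}.
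\end{equation}

We identify $S\subset O$ with its projection on $\Z^{d-1}$. We write $\Per(S)$ for the number of edges of $\Z^{d-1}$ leaving $S$, and $q(S):=\sum_Sq$, $\rho_S:=\lceil|S|^{1/(d-1)}\rceil$. For nonempty $S$, the isoperimetric inequality gives $\rho_S^{d-2}\le C\Per(S)$. A \emph{cutoff} for $S$ is a function $\chi$, supported in $\bX\cap\{x_d<-3\}$, that equals $\one_S$ on $O$. Its \emph{cost} is
\[
\CC(\chi):=\sum_{b=(x,y)\subset\bX}w(x)w(y)(D_b\chi)^2 .
\]

\begin{lemma}\label{lem:exch}
Let $\chi,\chi'$ be cutoffs for $S,S'$, possibly relative to different directions, whose supports are at distance at least $3$. If $|S'|\le|S|$, then $q(S')\le q(S)+\CC(\chi)+\CC(\chi')$.
\end{lemma}
\begin{proof}
Summation by parts and \eqref{eq:q} give
\[
Q(\chi w)=\CC(\chi)-\sum\chi^2wLw=\CC(\chi)+q(S).
\]
The function $u+\chi w$ is supported in $X\cup S$, and $u-(\chi w)(\cdot-e_d)$ is supported in $X\setminus(S+e_d)$. Since $Q(u+v)=Q(v)-2\sum vLu$, the values of $Q$ at these two functions are $\CC(\chi)-q(S)$ and $\CC(\chi)+q(S)$ respectively. Perform the first modification on $S'$ and the second on $S$. They do not interact, and \eqref{eq:opt} concludes the proof.
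\end{proof}

\begin{lemma}\label{lem:cost}
For every $\kappa\in(0,1/2]$ there is a small $c_\kappa>0$ such that the following holds when $N$ is large, depending on $\kappa$. Every nonempty $S\subset\{|x'|\le(1-\kappa)R\}$ with $\rho:=\rho_S\le c_\kappa R$ has a cutoff $\chi$ supported in $\{u<\rho,\ \dist_\infty(x',S)\le\rho\}$, with
\begin{equation}\label{eq:cost}
\CC(\chi)\le C\Per(S)\sum_{t=0}^{\rho}\frac{W_t}{1+t}\le C\Per(S)\log(2\rho).
\end{equation}
Here $W_t$ is the maximum of $w$ on the neighbours of the sites where $\chi\neq0$ and $\lfloor u\rfloor=t$.
\end{lemma}
\begin{proof}
For integer $t\ge0$, let $F_t$ be the convolution of $\one_S$ with the uniform probability on $\{-t,\dots,t\}^{d-1}$. Both $D_iF_t$ and $F_{t+1}-F_t$ are bounded by $C/(1+t)$ and have $\ell^1$ norm at most $C\Per(S)$. For the latter function this holds because consecutive probabilities can be coupled at bounded distance. Also $\sum F_t^2\le|S|\le C\rho\Per(S)$. On $\bX$ define
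\[
\chi(x):=(1-t/\rho)_+F_t(x'),\qquad t=\lfloor u(x)\rfloor .
\]
By Proposition \ref{prop:conv} this is a cutoff if $c_\kappa$ is small. Along an edge $t$ changes by at most $C$. Hence, on the edges of $\bX$ at a site $x$ of the support, $(D_b\chi)^2\le H(x',t)$ for a function $H$ with $\sum_{x'}H(x',t)\le C\Per(S)/(1+t)$. On each vertical line, the sum of $w$ over the sites of $\bX$ with $\lfloor u\rfloor=t$ telescopes and is at most $C$. This proves \eqref{eq:cost}.
\end{proof}

We may assume $c_\kappa\le\min(c_{1/2},\kappa/(10d))$. To compensate changes of volume we use a \emph{reservoir}: a cube $P\subset\{|x'|\le(1-\kappa)R\}$ with $\lfloor c_\kappa R\rfloor$ sites per side, regarded as a set of boundary sites for the opposite direction $-e$. Put $\Lambda_P:=q(P)/|P|$.

View $P$ as a torus. The translates of a cube with $\rho$ sites per side have perimeter at most $C\rho^{d-2}$, and the mean of $q(\cdot)$ over them is exactly $\Lambda_P\rho^{d-1}$. Given $S$ with $|S|\le|P|$ and any cutoff $\chi$ for $S$, apply Lemma \ref{lem:exch} to $S$ and to these translates, with $\rho=\rho_S-1$ and $\rho=\rho_S$. Averaging, we obtain
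\begin{equation}\label{eq:res}
\big|q(S)-\Lambda_P|S|\big|\le\CC(\chi)+C\rho_S^{d-2}\Big(1+\sum_{t=0}^{\rho_S}\frac{W_t^P}{1+t}\Big),
\end{equation}
where $W^P_t$ is the largest value of $W_t$ among the translates.

Consider the $2d$ reservoirs with $\kappa=1/2$ centred on the axes. By Lemmas \ref{lem:exch} and \ref{lem:cost}, their values $\Lambda_P$ differ by at most $CR^{-1}\log R$. Let $\Lambda$ be one of them. Then \eqref{eq:res} shows that, for every direction and every $S$ as in Lemma \ref{lem:cost},
\begin{equation}\label{eq:lag}
\big|q(S)-\Lambda|S|\big|\le C\Per(S)\log(2\rho_S).
\end{equation}

We now transfer \eqref{eq:lag} to $\R^d$. For a Lipschitz function $V$, set
\[
T(V):=2\,\partial_dV\,\nabla V-(|\nabla V|^2-\lambda V^2)e_d .
\]
When working near a point $x\in\partial\Omega$, we always choose the direction so that $-x_d=|x|_\infty$.

\begin{proposition}\label{prop:stress}
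There is $c_0>0$ such that, if $x\in\partial\Omega$, $2\le r\le c_0R$, and $\varphi$ is Lipschitz and supported in $B_r(x)$, then
\begin{equation}\label{eq:stress}
\Big|\int_\Omega(T(U)-\Lambda e_d)\cdot\nabla\varphi\Big|\le C\|\nabla\varphi\|_\infty\,r^{d-1}\log r .
\end{equation}
Moreover $\Lambda\to1$ as $N\to\infty$.
\end{proposition}
\begin{proof}
Let $\|\nabla\varphi\|_\infty=1$ and $\mathcal T:=\one_\Omega(T(U)-\Lambda e_d)$. By Lemma \ref{lem:lip}, the derivatives of $\mathcal T$ inside the simplexes and its jumps across their faces are $O(1/\delta)$. So is the difference between $\mathcal T_i$ and the current in \eqref{eq:div} on any nearby edge parallel to $e_i$. By Lemma \ref{lem:count}, the sum of $1/\delta$ over $B_{Cr}(x)$ is at most $Cr^{d-1}\log r$.

Since $|\varphi-\A\varphi|\le C$, an integration by parts lets us replace $\varphi$ by $\A\varphi$. Lemma \ref{lem:ext} and \eqref{eq:div} then give
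\[
\int\mathcal T\cdot\nabla\varphi=-\sum_O\varphi\,(q-\Lambda)+O(r^{d-1}\log r).
\]
On every coordinate line of $\Z^{d-1}$, $f$ is monotone on each side of $0$. Thus $x'\mapsto\varphi(x',f(x'))$ has variation at most $Cr$ on each line, and at most $Cr^{d-1}$ in total. For small $c_0$, \eqref{eq:lag} applies to the superlevel sets of its positive and negative parts, with $\kappa$ depending only on $d$. Integrating over the levels proves \eqref{eq:stress}.

Finally, take $r=c_0R$, rescale, and pass to the limit by Proposition \ref{prop:conv}. The limit of $T(U)$ is divergence free in $B_1$ and has the same normal component as $e_d$ on $\partial B_1$. Hence $\Lambda\to1$.
\end{proof}

Multiplying $u$ by $\Lambda^{-1/2}$, we assume from now on that $\Lambda=1$.

\section{Distance from the ball: proof of Theorem \ref{thm:up}}\label{sec:up}

Let $\varrho:=\sqrt{\mu_d/\lambda}$, so that $\varrho/R\to1$, and define
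\[
\phi(x):=\varrho\,\phi_1\Big(\frac{x-z}\varrho\Big),\qquad\psi:=U-\phi,\qquad K:=1+\sup_{\Omega}|\psi|,
\]
where $z$ minimizes $\int_\Omega\psi^2$ over $|z|\le R/10$. By Proposition \ref{prop:conv}, $|z|+K=o(R)$, and hence
\begin{equation}\label{eq:orth}
\int_\Omega\psi\nabla\phi=0 .
\end{equation}
Taylor's formula gives $|L\phi|\le CR^{-3}$, so $|L\psi|\le CR^{-3}$ on $X$. As $\phi=-\psi$ on $\partial\Omega$, we have
\begin{equation}\label{eq:incl}
B_{\varrho-CK}(z)\subset\Omega\subset B_{\varrho+CK}(z).
\end{equation}
Our aim is to bound $K$. We write $\phi_d:=\partial_d\phi$ and $n:=\nabla\phi/|\nabla\phi|$. Decreasing $c_0$, we have $\phi_d\ge c$ and $\partial_dU\ge0$ on the balls of Proposition \ref{prop:stress}.

\begin{lemma}\label{lem:lin}
For $x,r,\varphi$ as in Proposition \ref{prop:stress},
\begin{equation}\label{eq:lin}
\Big|\int_\Omega\big(2\phi_d\nabla\psi-2\psi\nabla\phi_d+2\partial_d\psi\nabla\psi-|\nabla\psi|^2e_d+\mathcal R\big)\cdot\nabla\varphi\Big|\le C\|\nabla\varphi\|_\infty r^{d-1}\log r,
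\end{equation}
where $|\mathcal R|\le C\frac KR\big(|\nabla\psi|+\frac KR\big)$. If $2r\le c_0R$ and $|a-\psi(x)|\le Cr$, then
\begin{equation}\label{eq:cacc}
r^{-d}\int_{\Omega\cap B_r(x)}|\nabla\psi|^2\le Cr^{-d-2}\int_{\Omega\cap B_{2r}(x)}(\psi-a)^2+C\frac{K^2}{R^2}+C\frac{\log r}r .
\end{equation}
\end{lemma}
\begin{proof}
For a Lipschitz vector field $Y$, the field $\NN(Y):=(\dv Y)e_d-\partial_dY$ is divergence free. Expanding $T(U)$ and using the equation for $\phi$,
\[
T(U)-e_d=2\phi_d\nabla\psi-2\psi\nabla\phi_d+T(\psi)-2\NN(U\nabla\phi)+F,
\]
where $F:=(|\nabla\phi|^2-\lambda\phi^2-1)e_d-2\phi\nabla\phi_d$. Regard $\phi$ as a function of $s=|\cdot-z|$ and let
\[
\gamma:=\frac{(\phi')^2-\lambda\phi^2-1-2\phi\phi''}{d-1},\qquad\text{so that}\qquad\gamma'=2\phi\Big(\frac{\phi'}s\Big)' .
\]
These two formulas give $F=\NN(\gamma\,(\cdot-z))$. Since $\gamma(\varrho)=\gamma'(\varrho)=0$, the field $Z:=\gamma\phi^{-2}(\cdot-z)$ is smooth near $\partial B_\varrho(z)$, and $R|Z|+R^2|\nabla Z|\le C$ by scaling. Now $\phi^2=\psi^2+U(2\phi-U)$. The fields $U\nabla\phi$ and $U(2\phi-U)Z$ vanish outside $\Omega$, so they do not contribute to \eqref{eq:stress}. This proves \eqref{eq:lin} with $\mathcal R=\lambda\psi^2e_d+\NN(\psi^2Z)$.

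For \eqref{eq:cacc}, take $\varphi=(\psi-a)\xi^2$, with $\xi$ a smooth cutoff between $B_r(x)$ and $B_{2r}(x)$. Both $\nabla\varphi$ and $\nabla\psi$ are bounded by $C$. The leading term is $(\phi_d+\partial_dU)|\nabla\psi|^2\xi^2\ge c|\nabla\psi|^2\xi^2$, and Young's inequality handles the others.
\end{proof}

For $2\le r\le c_0R/2$, set
\[
E(r):=\sup_{x\in\partial\Omega}r^{-d}\int_{\Omega\cap B_r(x)}|\nabla\psi|^2,\qquad\omega(r):=\frac{1+\log r}r+\frac{K^2}{R^2}\sqrt{\frac Rr}.
\]
The function $\omega$ is decreasing, $r\omega(r)$ is increasing, and $\omega(tr)\le Ct^{-1/2}\omega(r)$ for $t\ge1$.

\begin{lemma}\label{lem:flat}
Let $\tau>0$. If $1/r$, $r/R$ and $E(2r)$ are small enough, depending on $\tau$, then for all $x\in\partial\Omega$ the following inclusions hold inside $B_r(x)$:
\[
\{y:n(x)\cdot(y-x)>\tau r\}\subset\Omega\subset\{y:n(x)\cdot(y-x)>-\tau r\}.
\]
\end{lemma}
\begin{proof}
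Take a sequence along which the three quantities tend to zero. Up to a subsequence, $n(x)\to\nu$, $U(x+r\,\cdot)/r\to V$ uniformly on $B_2$, and $\one_\Omega(x+r\,\cdot)$ converges weakly to some $\vartheta\ge0$. Then $\nabla V=\vartheta\nu$, with $\vartheta=1$ on $\{V>0\}$, and $V\ge V(0)=0$. Therefore $V(y)=(\nu\cdot y-a)_+$ for some $a\ge0$, and $\vartheta=\one_{\{V>0\}}$. By Lemma \ref{lem:dens}, the rescaled sets have no limit points in $B_2\cap\{\nu\cdot y<a\}$. Hence $a=0$, and both inclusions follow.
\end{proof}

\begin{proposition}\label{prop:exc}
$E(r)\le C\omega(r)$ for $2\le r\le c_0R/2$.
\end{proposition}
\begin{proof}
Suppose that $\max E/\omega\to\infty$ along a sequence of optimal sets with $N\to\infty$. By \eqref{eq:cacc},
\begin{equation}\label{eq:top}
E(r)\le C(K^2/r^2+r^{-1}\log r),
\end{equation}
and in particular $E(c_0R/2)\to0$. Given $\tau>0$, let $s\ge2$ be the least radius such that $E\le\tau$ on $[s,c_0R/2]$. If $s>2$, then $E(s)=\tau$. Since $E\le C$, in this case $E/\omega\le C\tau^{-1}E(s)/\omega(s)$ on $[2,s]$. So the maximum of $E/\omega$ on $[s,c_0R/2]$ also diverges. Taking maximum points and letting $\tau\to0$ slowly, we find radii $r$ with
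\[
E(r)\to0,\qquad\frac{E(r)}{\omega(r)}\to\infty,\qquad E(tr)\le Ct^{-1/2}E(r)\quad\text{for }1\le t\le\frac{c_0R}{2r}.
\]
Here $r\to\infty$, and $r/R\to0$ by \eqref{eq:top}.

Let $x$ attain $E(r)$. Along a subsequence $n(x)\to\nu$, and by Lemma \ref{lem:flat} the sets $\Omega':=(\Omega-x)/r$ converge locally to $H=\{\nu\cdot y>0\}$. Define
\[
v(y):=\frac{\psi(x+ry)-a}{r\sqrt{E(r)}},
\]
with $a$ chosen so that $v$ has mean zero on $B_{1/2}(\nu)$. Then $\int_{\Omega'\cap B_t}|\nabla v|^2\le Ct^{d-1/2}$. Up to a subsequence, $v\to v_\infty$ in $L^2_{\rm loc}(H)$ and $\one_{\Omega'}\nabla v\rightharpoonup\one_H\nabla v_\infty$ in $L^2_{\rm loc}(\R^d)$.

Use \eqref{eq:lin} with a fixed rescaled test function and divide by $r^{d-1}\sqrt{E(r)}$. As $K^2/R^2\le\omega(r)$, only the first term survives. Thus $\int_H\nabla v_\infty\cdot\nabla\varphi=0$ for every $\varphi\in C^\infty_c(\R^d)$. The even reflection of $v_\infty$ is then harmonic, and the averages of $|\nabla v_\infty|^2$ on large balls tend to zero. Hence $v_\infty=0$.

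For $y\in\Omega'\cap B_2$, the segment from $y$ to $y+2e_d$ lies in $\Omega'$, and its upper half lies in a fixed compact subset of $H$. Integrating along these segments, the integral of $v^2$ over $\Omega'\cap B_2\cap\{|\nu\cdot y|<\tau\}$ is at most $C\tau$ for every fixed $\tau>0$. Therefore $\int_{\Omega'\cap B_2}v^2\to0$, and \eqref{eq:cacc} gives $E(r)\le o(E(r))+C\omega(r)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:osc}
There is $c_1>0$ such that, for $x\in\partial\Omega$ and $2\le r\le c_1R$,
\[
|\phi-\phi(x)|\le C\min\{K,r\sqrt{\omega(r)}\}\qquad\text{on }B_r(x)\cap\big(\Omega\triangle\{\phi>\phi(x)\}\big).
\]
\end{lemma}
\begin{proof}
The bound by $K$ follows from \eqref{eq:incl}. Let $r_0$ be the radius at which $\omega$ equals a small dimensional constant. For $r\le r_0$ the other bound is trivial. For $r_0\le s\le cR$ and $y\in\partial\Omega$, Lemma \ref{lem:flat} and Proposition \ref{prop:exc} show that $B_{s/2}(y+sn(y))\subset\Omega$. Let $m(y,s)$ be the mean of $\psi$ on this ball. Then $|m(y,s)-\psi(y)|\le Cs$, and the Poincar\'e inequality gives $|m(y,2s)-m(y,s)|\le Cs\sqrt{\omega(s)}$. Summing over dyadic scales down to $r_0$,
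\[
|m(y,16r)-\psi(y)|\le Cr\sqrt{\omega(r)} .
\]
If $|y-x|\le4r$, the balls defining $m(x,16r)$ and $m(y,16r)$ overlap in a fixed proportion. Hence $|\phi(y)-\phi(x)|=|\psi(y)-\psi(x)|\le Cr\sqrt{\omega(r)}$ on $\partial\Omega\cap B_{4r}(x)$.

Finally, from a point of the symmetric difference, move parallel to $n(x)$ in the sense that increases $|\phi-\phi(x)|$. By Lemma \ref{lem:flat}, we meet $\partial\Omega$ inside $B_{4r}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:up}]
It suffices to show that $K\le C(\log R)^2$, since counting sites in \eqref{eq:incl} gives $|\varrho-R|\le CK$. Assume that $K/(\log R)^2\to\infty$ along a sequence.

For $|a|\le K$, put $\Xi:=U-(\phi-a)_+$ near $\overline\Omega$. Then $|\Xi|\le CK$ and $\one_\Omega\nabla\psi=\nabla\Xi-(\one_\Omega-\one_{\{\phi>a\}})\nabla\phi$. Let $\varphi$ be smooth and supported in $B_r(x)$, with $x\in\partial\Omega$, $2\le r\le c_0R/2$ and $|\nabla\varphi|\le C/r$. By \eqref{eq:lin} and Proposition \ref{prop:exc},
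\begin{equation}\label{eq:weak}
\Big|\int\Xi\dv(\phi_d\nabla\varphi)+\int_\Omega\psi\nabla\phi_d\cdot\nabla\varphi\Big|\le Cr^{d-1}\omega(r)+C\int_{\Omega\triangle\{\phi>a\}}|\nabla\phi\cdot\nabla\varphi| .
\end{equation}

\smallskip
{\em Part 1: the scale $R$.} By \eqref{eq:int}, a subsequence of $\psi(z+\varrho\,\cdot)/K$ converges locally uniformly in $B_1$ to a bounded solution $v$ of $\Delta_cv+\mu_dv=0$. We claim that $v=0$.

Let $\zeta$ be smooth, supported near a point of $\partial B_1$, and such that
\begin{equation}\label{eq:robin}
\partial_s\zeta+(d-1)\zeta=0\quad\text{on }\partial B_1,
\end{equation}
where $\partial_s$ is the radial derivative. Since $\partial_d\phi_1$ also satisfies \eqref{eq:robin}, the function $\varphi:=(\zeta/\partial_d\phi_1)((\cdot-z)/\varrho)$ obeys $|\nabla\phi\cdot\nabla\varphi|\le C|\phi|/R^2$. With $a=0$, the right-hand side of \eqref{eq:weak} is at most $CR^{d-2}(\log R+K^2/R)=o(KR^{d-2})$. In the limit,
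\[
\int_{B_1}v\,(\Delta_c+\mu_d)\zeta=0 .
\]
A partition of unity that is radially constant near $\partial B_1$ extends this identity to every smooth $\zeta$ satisfying \eqref{eq:robin}. Testing with the eigenfunctions of the Robin problem, we see that $v$ is in the kernel of $\Delta_c+\mu_d$ with condition \eqref{eq:robin}.

This kernel is spanned by the functions $\partial_i\phi_1$. Indeed, let $h_l$ be the regular radial profile for spherical harmonics of degree $l$. The profile $h_0=\phi_1$ violates \eqref{eq:robin}, while $h_1=-\phi_1'$ satisfies it and is positive on $(0,1]$. For $l\ge2$, Sturm comparison gives $h_l>0$ on $(0,1]$ and $h_l'(1)/h_l(1)>h_1'(1)/h_1(1)$. By \eqref{eq:orth}, $v=0$. Thus $\psi=o(K)$ outside a set of volume $o(R^d)$ in $\Omega$, and likewise in $X$.

\smallskip
{\em Part 2: the smaller scales.} Fix $x\in\partial\Omega$ and take $a=\phi(x)=-\psi(x)$. Let $\pi_r$ be a fixed smooth radial probability density, rescaled to $B_r(x)$, and set $m(r):=\int\Xi\,\pi_r$. Since $\Xi(x)=0$, we have $|m(r)|\le Cr$. Let $\varphi$ be the radial solution of $\Delta_c\varphi=r^{d-2}(\pi_r-\pi_{r/2})$ supported in $B_r(x)$. As $(y-x)\cdot\nabla\phi(y)=\phi(y)-a+O(r^2/R)$ on this ball,
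\[
|\nabla\phi\cdot\nabla\varphi|\le C\big(|\phi-a|/r^2+1/R\big).
\]
Moreover $\dv(\phi_d\nabla\varphi)=\phi_d(x)\Delta_c\varphi+O(1/(rR))$. By \eqref{eq:weak} and Lemma \ref{lem:osc},
\[
|m(r)-m(r/2)|\le C\big(r\omega(r)+Kr/R\big).
\]
Summing over dyadic scales up to $\tau R$, with $\tau>0$ small and fixed,
\[
|m(\tau R)|\le C\big((\log R)^2+K^2/R+\tau K\big)\le C\tau K+o(K).
\]
On the other hand, $\Xi=\psi-\psi(x)$ on $\Omega\cap\{\phi>a\}$. By Part 1 and \eqref{eq:incl}, $|m(\tau R)|\ge c|\psi(x)|-o(K)$, uniformly in $x$. Since $\tau$ is arbitrary, $K':=1+\sup_{\partial\Omega}|\psi|=o(K)$.

Lemma \ref{lem:sub}, applied to $(|\psi|-K')_+\one_X$, and Part 1 now give $\max_X|\psi|=o(K)$. As $|\phi-\A\phi|\le C/R$, we conclude that $K=o(K)$, which is absurd.
\end{proof}

\section{Steps near the axes: proof of Theorem \ref{thm:low}}\label{sec:low}

In this section we redefine $K:=(\log R)^2$. By Section \ref{sec:up} and \eqref{eq:int},
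\begin{equation}\label{eq:sofar}
|\psi|\le CK\ \text{ on }\overline\Omega,\qquad|D_i\psi|\le C\min(1,K/\delta)\ \text{ on }X,\qquad E(s)\le Cs^{-1}\log s .
\end{equation}
We work near the pole $p:=z-\varrho e_d$. Fix $\eps\in(0,1/100)$, to be chosen later. The constants $c,C$ will not depend on it. Let
\[
r_1:=R^{\frac12+\eps}\le r\le r_2:=R^{\frac12+2\eps},\qquad k:=r^2/\varrho,\qquad\ell:=\varrho/r .
\]
Within distance $r$ of $p$ there are about $k$ steps, with mean spacing about $\ell$. Note that $r=k\ell$, and that both $k$ and $\ell/k$ exceed a positive power of $R$. All $o(\cdot)$ terms are uniform in $r$.

Set
\[
g:=x_d-u,\qquad g_0:=x_d-\phi=g+\psi,
\]
so that $g=f$ on $O$. With $t=\varrho-|x-z|$ we have $\phi=t+O(t^2/R)$, and hence
\begin{equation}\label{eq:g0}
g_0-p_d=|x-z|+x_d-z_d+O(t^2/R).
\end{equation}
It follows that, for some $C_0$, the sites within distance $2$ of $\bX$ where $u\le2r$ and $g\le p_d+5k$ lie in $B_{C_0r/2}(p)$. Let $\BB:=\bX\cap B_{C_0r}(p)$. On $\bX\cap B_{2C_0r}(p)$ we have
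\begin{equation}\label{eq:geom}
|D_ig_0|\le\frac C\ell,\qquad g_0-p_d=\frac{|x'-p'|^2}{2\varrho}+O\Big(\frac{(|t|+k)^2}R\Big),\qquad f-p_d=\frac{|x'-p'|^2}{2\varrho}+O(K).
\end{equation}

The \emph{steps} are the sites of $\bX$ with a horizontal neighbour outside $\bX$. Let $\Sigma_M$ be the set of $x\in\BB$ such that $\Box_M(x)$ contains a step. The relevant steps lie in $O(k)$ horizontal sections of $\bX$, each of which is monotone. By Lemma \ref{lem:count},
\begin{equation}\label{eq:steps}
|\Sigma_M|\le CM^2kr^{d-2},\qquad1\le M\le\sqrt R .
\end{equation}
Let $G(x)$ be the maximum of $|D_b\psi|$ over the edges $b\subset\bX\cap\Box_2(x)$. Let $G'(x)$ be the maximum of $|D_b\psi^+-D_b\psi|$ over the same edges.

\begin{lemma}\label{lem:G}
One has
\begin{equation}\label{eq:G}
\sum_\BB G\le CK^2r^{d-1},\qquad\sum_\BB G^2\le CK^3kr^{d-2}.
\end{equation}
For fixed large $M$, large $N$ and $x\in\BB\setminus\Sigma_M$, one has $G(x)^2\le CM^{-1}\log M$ and
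\begin{equation}\label{eq:GM}
G(x)^2+M^2G'(x)^2\le\frac C{M^d}\sum_{b\subset\bX\cap\Box_M(x)}(D_b\psi)^2+\frac C{\ell^2}\one_{\{\delta(x)\le CM\}}+R^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:sofar} and Lemma \ref{lem:count}. Let $x\in\BB\setminus\Sigma_s$, with $20\le s\le\sqrt R$. Inside $\Box_s(x)$, the set $\bX$ is either everything or a half-space $\{y_d\ge j\}$. In the second case, extend $u$ from $\bX$ as an odd function under the reflection $\sigma$ in $\{y_d=j\}$. In both cases we get a solution $\tilde u$ of $L\tilde u=0$ in $\Box_{s-1}(x)$.

Put $\tilde\psi:=\tilde u-\phi$. On the reflected part $\tilde\psi=-\psi\circ\sigma-(\phi+\phi\circ\sigma)$. Here $\phi+\phi\circ\sigma$ is $O(K+s^2/R)=O(K)$, and its gradient is $O(1/\ell)$. Thus $|\tilde\psi|\le CK$, and \eqref{eq:int} gives $G(x)\le CK/s$. Summing dyadically by \eqref{eq:steps}, and using $r^d/R\le Ckr^{d-2}$, we obtain the second bound in \eqref{eq:G}.

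Taking $s=M$ and applying \eqref{eq:int} to $D_i\tilde\psi$, whose Laplacian is $O(R^{-2})$, gives \eqref{eq:GM}. An edge of $\bX$ either has an end in $X$, and then the simplexes containing it lie in $\overline\Omega$, or has both ends in $O$, and then $|D_b\psi|\le C/\ell$. So, if $\delta(x)\le CM$, the bound on $G(x)$ follows from \eqref{eq:GM} and the estimate of $E(CM)$. Otherwise, use \eqref{eq:int} for $D_i\psi$ at scale $c\delta(x)$ and the estimate of $E(C\delta(x))$.
\end{proof}

The error in \eqref{eq:lin} is as large as the effect we want to detect. Near the pole we therefore return to the exact identity \eqref{eq:div}.

\begin{lemma}\label{lem:pole}
Let $\varphi$ be defined on the sites within distance $2$ of $\bX$ and supported in $B_{C_0r/2}(p)$, with $|\varphi|\le1$ and $|D_b\varphi|\le a$. Then
\begin{align*}
\sum_O\varphi\,(q-1)={}&-\sum_{b\subset\bX}D_b(\psi+\psi^+)D_b\varphi\\
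&+O\Big(\sum_{b\subset\bX}\big(G^2+G/\ell\big)|D_b\varphi|+akr^{d-2}\Big)+o(r^{d-2}),
\end{align*}
where functions of sites are evaluated at the first end of $b$.
\end{lemma}
\begin{proof}
Sum \eqref{eq:div} against $\varphi$. The current is bounded, and it vanishes on the edges not contained in $\bX$, except next to the steps. By \eqref{eq:steps}, the edges near the steps contribute $O(akr^{d-2})$. On the other edges of $\bX$, the definition of $J$ and $\nabla\phi=e_d+O(1/\ell)$ give
\[
J_b[u]-J_b[\phi]=D_b(\psi+\psi^+)+O(G^2+G/\ell+Kr/R^2).
\]
The last error contributes $O(Kr^{d+1}/R^2)=o(r^{d-2})$.

It remains to sum $(J[\phi]-e_d)_bD_b\varphi$ over $b\subset\bX$, which we do by parts. By Lemma \ref{lem:cons}, $\dv J[\phi]=O(R^{-3})$. On the $O(r^{d-1})$ vertical edges leaving $\bX$, we have $J_d[\phi]-1=O(\ell^{-2}+K/R)=O(\ell^{-2})$. On the $O(kr^{d-2})$ horizontal ones, $J_i[\phi]=O(1/\ell)$. The total is $O(r^{d-2}k/\ell)$.
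\end{proof}

Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$, with $\zeta'<0$ on $(1,4)$. Let $\varphi_r(x):=\zeta(|x-p|^2/r^2)$; we may assume $C_0\ge4$. The next result shows that the logarithm in \eqref{eq:lag} is attained near the pole, with a definite sign.

\begin{proposition}\label{prop:sign}
If $\eps$ is small enough and $N$ is large, then
\[
\sum_O\varphi_r\,(q-1)\ge cr^{d-2}\log R\qquad\text{for all }r\in[r_1,r_2].
\]
\end{proposition}
\begin{proof}
Set
\[
\Phi(s):=\zeta\Big(\frac{2(s-p_d)}k\Big),\quad\theta:=\zeta\Big(\frac{u^2}{r^2}\Big),\quad\eta:=-\theta\,\Phi'(g),\quad\WW:=\sum_{b\subset\bX}\eta\,(D_b\psi)^2 .
\]
We have $0\le\eta\le C/k$ and $|D_b\eta|\le C/k^2$. Multiplying \eqref{eq:GM} by $\eta$ and using \eqref{eq:G}, for fixed $M$,
\begin{equation}\label{eq:W}
\sum_{\BB\setminus\Sigma_M}\eta\,(G^2+M^2G'^2)\le C\WW+o(r^{d-2}).
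\end{equation}
The proof has three parts.

\smallskip
{\em Part 1: comparison with the level sets of $f$.} Apply Lemma \ref{lem:pole} to $\varphi:=\theta\,(\Phi(g_0)-\Phi(g_0-\psi))$, with $a=C/k$. By \eqref{eq:geom}, $\varphi=\varphi_r-\Phi(f)+O(k/R)$ on $O\cap\BB$, and this error sums to $o(r^{d-2})$. By \eqref{eq:geom} and Taylor's formula, on the edges of $\bX$,
\[
D_b\varphi=-\eta\,D_b\psi+O\big(G^2/k^2+K/(kr)\big).
\]
By \eqref{eq:G}, the remainder contributes $O(K^3r^{d-2}/k)$ in Lemma \ref{lem:pole}. The sites of $\Sigma_M$ contribute $O(M^2r^{d-2})$. The other sites give $2\WW$ up to an error of the same size and an error
\[
C\sum_{\BB\setminus\Sigma_M}\eta\,(GG'+G^3+G^2/\ell)\le C\sqrt{M^{-1}\log M}\;\WW+o(r^{d-2}),
\]
where we used Lemma \ref{lem:G} and \eqref{eq:W}. Fixing $M$ large, depending only on $d$, we get
\begin{equation}\label{eq:I}
\sum_O(\varphi_r-\Phi(f))(q-1)\ge\tfrac53\WW-Cr^{d-2}.
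\end{equation}

\smallskip
{\em Part 2: removal of one step.} For $j\in\Z$ let $S_j:=\{f\le j\}\subset O$ and $\alpha_j:=\Phi(j)-\Phi(j+1)$. Then $\Phi(f)=\sum_j\alpha_j\one_{S_j}$, $0\le\alpha_j\le C/k$ and $\sum_j\alpha_j=1$. We only consider $j$ with $\alpha_j>0$, for which $|S_j|\le Cr^{d-1}$.

We first choose a reservoir of small cost. Take $\kappa=\eps^2$ and $P\subset\{|x'|\ge(1-2\kappa)R\}$. Near the supports of its cutoffs $|\partial_d\phi|\le C\eps$. Since $\delta\ge cu$, \eqref{eq:sofar} gives $W_t^P\le C\min(1,\eps+K/(1+t))$. Moreover, by \eqref{eq:lag}, $|\Lambda_P-1|\le C\log R/(c_\kappa R)$. Thus, for large $N$ and every cutoff $\chi_j$ for $S_j$, \eqref{eq:res} yields
\begin{equation}\label{eq:Sj}
\sum_{S_j}(q-1)\ge-\CC(\chi_j)-C\eps\,r^{d-2}\log R .
\end{equation}

For $\beta\ge1$, let $\Theta_\beta$ be the piecewise--linear function on $\R$ with values $\min\{1,(1-i/\beta)_+\}$ at the integers $i$. Its slopes lie in $[-1/\beta,0]$ and add up to $-1$. Therefore
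\begin{equation}\label{eq:Theta}
\sum_{j\in\Z}\big(\Theta_\beta(s-j)-\Theta_\beta(s'-j)\big)^2\le\frac{(s-s')^2}\beta .
\end{equation}
Also, $\sum_j(\Theta_\beta(s-j)-\Theta_{\beta'}(s-j))^2\le C(\beta-\beta')^2/\beta$ when $|\beta-\beta'|\le1$. On $\bX$ define
\[
\chi_j:=\theta\,\Theta_\beta(g-j),\qquad\beta:=\max(1,u/\ell).
\]
Since $g=f$ is an integer on $O$, this is a cutoff for $S_j$, supported in $\BB$.

The variation of $g$ along an edge affects only indices with $|j-g|\le C\beta$, and for these $\alpha_j\le-\Phi'(g)+C\beta/k^2$. We also have $|D_bg|\le|D_b\psi|+C/\ell$, $|D_b\beta|\le C/\ell$ and $|D_b\theta|\le C/r$. By the triangle inequality in the weighted $\ell^2$ norm and Young's inequality,
\[
\sum_j\alpha_j(D_b\chi_j)^2\le\tfrac54\Big(\eta+\frac C{k^2}\Big)(D_b\psi)^2+\frac C{k\beta\ell^2}+\frac C{r^2}.
\]
On $\BB$ we have $u\ge c(x_d-f)-CK$, so the sum of $1/\beta$ over each vertical line is at most $C\ell\log k$. By Lemma \ref{lem:G}, we may take $M$ so large that $w(x)w(y)\le16/15$ on the edges starting in $\BB\setminus\Sigma_M$. Using \eqref{eq:steps} and \eqref{eq:G}, we obtain
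\[
\sum_j\alpha_j\CC(\chi_j)\le\tfrac43\WW+Cr^{d-2}\log k .
\]
Since $\log k\le5\eps\log R$, \eqref{eq:Sj} gives
\begin{equation}\label{eq:II}
\sum_O\Phi(f)(q-1)\ge-\tfrac43\WW-C\eps\,r^{d-2}\log R .
\end{equation}

\smallskip
{\em Part 3: the energy of the steps.} We show that $\WW\ge cr^{d-2}\log R$. Suppose $p_1\ge0$; otherwise we look in the direction $-e_1$. Consider the two--dimensional slices obtained by fixing $x_i$, with $|x_i-p_i|\le cr$, for $1<i<d$. There are at least $cr^{d-2}$ of them. In each slice, let $Y$ be the part of $\bX$ where $1.2r\le x_1-p_1\le1.8r$ and $x_d\le f+2\ell$. By \eqref{eq:geom}, $\eta\ge c/k$ on $Y$.

On the interval $1.3r\le x_1-p_1\le1.7r$, the function $f$ is nondecreasing and grows by at least $ck$. So for at least $ck$ integers $j$ there is $a_j$ in this interval with $f(a_j)\le j<f(a_j+1)$. By \eqref{eq:geom}, $|f-j|\le C_1K$ within distance $\ell$ of $a_j$. For each integer $s\in(C_1K,\ell]$, take the path that starts from $O$ at $x_1=a_j-s$, rises to height $j+s$, moves to $x_1=a_j+s$, and descends to $O$. For fixed $j$ these paths lie in $Y$, share no edges, and have length at most $Cs$. Along each of them $\Theta_1(g-j)$ goes from $1$ to $0$. By the Cauchy--Schwarz inequality,
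\[
\sum_{b\subset Y}\big(D_b\Theta_1(g-j)\big)^2\ge\sum_{C_1K<s\le\ell}\frac cs\ge c\log R .
\]
Summing over $j$ with \eqref{eq:Theta} gives $\sum_{b\subset Y}(D_bg)^2\ge ck\log R$. On the other hand, $\sum_{b\subset Y}(D_bg_0)^2\le Cr/\ell=Ck$. Hence $\sum_{b\subset Y}(D_b\psi)^2\ge ck\log R$, and the claim follows by summing over the slices.

Adding \eqref{eq:I} and \eqref{eq:II} and choosing $\eps$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Fix $\eps$ as in Proposition \ref{prop:sign} and let $\Gamma:=\int_{r_1}^{r_2}r^{1-d}\varphi_r\,dr$. For $\varphi=\varphi_r$, all the errors in Lemma \ref{lem:pole} are $o(r^{d-2})$, by \eqref{eq:G}. Integrating in $r$ and summing by parts,
\begin{equation}\label{eq:Gamma}
c(\log R)^2\le\sum_{\bX}(\psi+\psi^+)\,\Delta_{\bX}\Gamma,
\end{equation}
where $\Delta_{\bX}$ is the Laplacian of the graph induced on $\bX$.

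The function $\Delta_c\varphi_r$ is radial with integral zero. By scaling, $\Delta_c\Gamma$ therefore vanishes unless $|x-p|\in[r_1,2r_1]\cup[r_2,2r_2]$, where it is $O(|x-p|^{-d})$. Moreover, $\Gamma$ is constant on $B_{r_1}(p)$ and $\Delta\Gamma-\Delta_c\Gamma=O(|x-p|^{-d-2})$. The edges leaving $\bX$ carry a total variation of $\varphi_r$ of at most $C(r^{d-1}k/r^2+kr^{d-2}/r)=Cr^{d-2}/\ell$. Hence $\sum_{\bX}|\Delta_{\bX}\Gamma|\le C$. Since $\sum_{\bX}\Delta_{\bX}\Gamma=0$, \eqref{eq:Gamma} implies
\begin{equation}\label{eq:osc}
\operatorname*{osc}_{\bX\cap B_{3r_2}(p)}\psi\ge c(\log R)^2 .
\end{equation}

Now let $y,\rho_1,\rho_2$ be as in the statement. We may assume $\rho_2-\rho_1\le K$, and then $|y-z|\le CK$ by Theorem \ref{thm:up}. Put $h:=R^{4/5}$ and $s:=x_d-p_d+CK$, with $C$ such that $s\ge0$ on $X\cup\partial X$. On $\partial X$ we have $\psi=|x-z|-\varrho+o(1)$ and $\rho_1\le|x-y|\le\rho_2+1$. Near $p$, the gradient of $|x-z|-|x-y|$ is $O(K/R)$. So there is a constant $a=O(K)$ such that
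\[
|\psi-a|\le\rho_2-\rho_1+2\qquad\text{on }\partial X\cap B_{3h}(p).
\]
In $X\cap\{|x'-p'|\le h,\ s\le h\}$ we use the barrier
\[
V:=C_2Kh^{-2}\big(|x'-p'|^2+d\,s(2h-s)\big).
\]
It is nonnegative, at least $C_2K$ on the lateral and upper sides, and $\Delta V=-2C_2K/h^2$. Since $|\Delta\psi|\le CK/R^2$ on $X$, for large $C_2$ the maximum principle gives $|\psi-a|\le\rho_2-\rho_1+2+V$. Finally, $V=o(1)$ on $B_{3r_2}(p)$, and \eqref{eq:osc} yields $\rho_2-\rho_1\ge c(\log R)^2$.
\end{proof}

\end{document}
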